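\documentclass[a4paper,12pt]{article}

\usepackage[english]{babel}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\eqdef}{\mathrel{\mathop:}=}
\newcommand{\prob}[1]{\mathbf{P}\left[ #1 \right]}
\newcommand{\esp}[1]{\mathbf{E}\left[ #1 \right]}

\title{\bf Analyticity of the Current in the TASEP with a Slow Bond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the totally asymmetric exclusion process on $\ZZ$ in which one bond has rate $r$ instead of $1$. Janowsky and Lebowitz derived a formal power series in $r$ for its maximal current, and whether this series converges has remained open. We prove that it has a positive radius of convergence and that it represents the current wherever it converges on the positive axis. Moreover, the current is analytic on the whole interval $[0,1)$, and the currents of the finite open systems converge to it exponentially fast in a complex neighborhood of every compact subinterval. For the partially asymmetric process we obtain analyticity and exponential convergence up to the critical rate. The proof uses a multi-type particle system in which a perturbation of the slow bond creates successive generations of second class particles.
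\end{abstract}

\section{Introduction}

Let $0 \leq q < 1$ and $r \geq 0$. The asymmetric simple exclusion process with a slow bond is a Markov process $(\eta_t)_{t \geq 0}$ on $\{0,1\}^{\ZZ}$, where $\eta(x) = 1$ means that the site $x$ carries a particle. Particles jump onto empty neighboring sites, at rate $1$ to the right and at rate $q$ to the left. Across the bond between $0$ and $1$, both rates are multiplied by $r$. The generator acts on cylinder functions by
\begin{equation} \label{gen}
\Omega_r f(\eta) \eqdef \sum_{x \in \ZZ} r_x \Bigl[ \eta(x)\bigl(1-\eta(x+1)\bigr) + q\,\eta(x+1)\bigl(1-\eta(x)\bigr) \Bigr] \bigl[ f(\eta_{x,x+1}) - f(\eta) \bigr],
\end{equation}
where $r_0 \eqdef r$, $r_x \eqdef 1$ for $x \neq 0$, and $\eta_{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. The case $q=0$ is the TASEP with a slow bond of Janowsky and Lebowitz \cite{JL1,JL2}.

Let $\sigma$ be the step configuration, in which exactly the sites $x \leq 0$ are occupied. For the process started from $\sigma$, let $N_t$ be the net number of particles which cross the slow bond before time $t$. The \emph{current} is
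\[
j(r) \eqdef \lim_{t \to \infty} \frac{\esp{N_t}}{t}.
\]
In the homogeneous system it equals $j(1) = a \eqdef (1-q)/4$. We put
\[
r_c \eqdef \inf \{ r \geq 0 : j(r) \geq a \}.
\]
Since $j(r) \leq r$, we have $a \leq r_c \leq 1$. No formula for $j$ is known, and the basic problem is to describe this function on $[0,r_c)$.

We also need finite systems. On $\Lambda_L \eqdef \{-L+1,\ldots,L\}$, keep the jumps of \eqref{gen} inside $\Lambda_L$, fill the site $-L+1$ at rate $1$ and empty the site $L$ at rate $1$. We call this the \emph{open system} and denote its generator by $\Omega_{L,r}$. The restriction of $\sigma$ can be reached from every configuration, so there is a unique stationary measure $\mu_{L,r}$, and its weights are rational functions of $r$. Writing $\langle f \rangle_\mu \eqdef \int f\,d\mu$, the stationary current is the rational function
\begin{equation} \label{jL}
j_L(r) \eqdef r \langle w \rangle_{\mu_{L,r}}, \qquad w(\eta) \eqdef \eta(0)\bigl(1-\eta(1)\bigr) - q\,\eta(1)\bigl(1-\eta(0)\bigr).
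\end{equation}

\bigskip

Most earlier work concerns $q=0$. In this case $j(r)$ is the largest current of a stationary measure, it is continuous, and it equals $1/4$ for $r \geq 1$ (see \cite{Sep,CLST}). Its behavior at $r=1$ is described by the following two results. Both were stated for the time constant $1/j(r)$ of the associated last passage percolation model.

\begin{theo} \label{known}
Let $q = 0$.
\begin{itemize}
\item[(i)] (Basu, Sidoravicius and Sly \cite{BSS}) $j(r) < 1/4$ for all $r < 1$, i.e., $r_c = 1$.
\item[(ii)] (Sarkar, Sly and Zhang \cite{SSZ}) For every $k \geq 1$, $1/4 - j(r) = o\bigl((1-r)^k\bigr)$ as $r \uparrow 1$.
\end{itemize}
\end{theo}

Basu, Sarkar and Sly \cite{BSaS} went on to prove that, for $q=0$ and $r<1$, the process started from $\sigma$ converges weakly to a stationary measure.

Quantitative information on $j$ comes mainly from a power series. Janowsky and Lebowitz \cite[Theorem 1]{JL2} proved that, for $q = 0$,
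\begin{equation} \label{stab}
j_{L'}(r) = j_L(r) + O(r^{L+2}) \quad \text{as } r \to 0, \qquad L \leq L'.
\end{equation}
Thus the Taylor coefficients of $j_L$ at $0$ stabilize, and they define a formal series
\begin{equation} \label{series}
\sum_{k \geq 1} c_k r^k = r - \frac{3}{2} r^2 + \frac{19}{16} r^3 - \frac{21535}{27648} r^4 + \cdots
\end{equation}
They also predicted that $j_L(r)$ approaches $j(r)$ exponentially fast for every $r<1$. Costin, Lebowitz, Speer and Troiani \cite{CLST} computed sixteen coefficients and based their analysis on the following unproved statement, which they called \emph{Assumption A}: the series \eqref{series} has a nonzero radius of convergence, and its sum is $j(r)$ at every $r \geq 0$ where it converges. They further suggested that the finite volume currents converge in a complex region around the origin.

The obstacle is that the poles of $j_L$, which play the role of Lee--Yang zeros, could accumulate at the origin. They could also accumulate at a point of $(0,1)$ and produce a second phase transition. To our knowledge, it was not even known that $j$ is differentiable at every point of $(0,1)$.

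\bigskip

We approach these questions with an idea of Sonigo \cite{Son}. He studied a semi-infinite TASEP whose entrance rate has a small part $\epsilon$ depending on the configuration near the origin. He sorted the particles due to this perturbation into generations, each of which can only be created while the previous one is next to the boundary. A uniform bound on the mean time that one such particle spends there makes each generation cost a factor $C\epsilon$, and he deduced the expansion of the flux to first order.

Each side of a slow bond is a semi-infinite system fed by the other side, and the same picture applies to a perturbation of $r$. To reach all orders we need an exponential bound on the probability that a second class particle is near the origin at time $t$. In \cite{Son} such a particle is killed at the boundary. Here it cannot be killed, and it may cross the slow bond many times. We show that it escapes. When $j(r) < a$, both half-lines could carry more particles than the slow bond lets through. We fill this spare capacity with third class particles, and these pile up between the second class particle and the origin. To control the order of the particles when $q>0$, we use the reversible label process of Bal\'azs and Sepp\"al\"ainen \cite{BS}.

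\bigskip

In section \ref{Harris} we construct all the processes from one family of Poisson clocks. Section \ref{Open} contains three facts about open systems. In section \ref{Multi} we introduce the multi-type system and prove that the second class particle escapes. In section \ref{Orders} we sum over the generations, for an arbitrary finite range perturbation of the dynamics, and we obtain the two main results of the paper.

\begin{theo} \label{main1}
Let $q=0$. The current $j$ is real analytic on $[0,1)$, and this function has no analytic continuation through $r=1$. The series \eqref{series} has a radius of convergence in $(0,1]$, and its sum is $j(r)$ at every $r \geq 0$ where it converges.
\end{theo}

\begin{theo} \label{main2}
Let $0 \leq q < 1$ and $0 \leq \bar r < r_c$. There exist an open set $U \subset \CC$ containing $[0,\bar r]$ and constants $L_0, C, c > 0$ such that the following holds.
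\begin{itemize}
\item[(i)] The restriction of $j$ to $[0,\bar r]$ extends holomorphically to $U$. For $L \geq L_0$, the function $j_L$ has no pole in $U$ and
\[
\sup_{z \in U} |j_L(z) - j(z)| \leq C e^{-cL}.
\]
\item[(ii)] For $r \in [0,\bar r]$, the process started from $\sigma$ converges to a stationary measure $\mu_r$. For every cylinder function $f$, the map $r \mapsto \langle f \rangle_{\mu_r}$ extends holomorphically to $U$, and there is a constant $C_f$ such that $\left| \esp{f(\eta_t)} - \langle f \rangle_{\mu_r} \right| \leq C_f e^{-ct}$ for all $t \geq 0$.
\end{itemize}
\end{theo}

Theorem \ref{main1} proves Assumption A and shows that $r=1$ is the only singular point of $j$ on the positive axis. Theorem \ref{main2} gives the exponential convergence predicted in \cite{JL2}. Its proof uses neither last passage percolation nor exact formulas, and Theorem \ref{known} is only needed to deduce Theorem \ref{main1}. We do not determine the radius of convergence, which is expected to be $1$ \cite{JL2}, nor the value of $r_c$ when $q>0$.

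\section{The Harris construction} \label{Harris}

We use a graphical representation in the sense of Harris \cite{Har}. The \emph{bond} $x$ joins the sites $x$ and $x+1$. It carries a Poisson process of \emph{right rings} with rate $r_x$ and a Poisson process of \emph{left rings} with rate $qr_x$. All these processes are independent. We denote the whole family by $\Ncal$ and its filtration by $(\Fcal_t)$. At a right ring of $x$, a particle at $x$ jumps to $x+1$ if that site is empty. A left ring acts in the opposite direction.

The open system on an interval $\{x_1,\ldots,x_2\}$ uses the bonds $x_1-1,\ldots,x_2$. A right ring of $x_1-1$ fills $x_1$, a right ring of $x_2$ empties $x_2$, and the left rings of these two bonds are ignored. We only use intervals for which neither boundary bond is the slow bond. Running several processes with the same rings is the \emph{basic coupling}. It preserves the coordinatewise order.

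Let $\Xcal_R$ be the set of configurations equal to $\sigma$ outside $\Lambda_R$. Take $R < L < L' \leq \infty$, with $\Lambda_\infty \eqdef \ZZ$, and start the systems on $\Lambda_L$ and $\Lambda_{L'}$ from the same element of $\Xcal_R$. They agree on $\Lambda_L$ until a particle reaches $L$ or a hole reaches $-L+1$. Either event requires $L-R$ successive right rings on prescribed bonds of rate $1$. By the Chernoff bound for a Poisson variable,
\begin{equation} \label{speed}
\prob{\text{the two systems differ on } \Lambda_L \text{ before time } t} \leq 2e^{2t+R-L}.
\end{equation}
This remains true if both systems undergo the same additional changes inside $\Lambda_R$.

A \emph{height function} of a configuration $\eta$ is a function $H$ on the bonds such that $H(x-1) - H(x) = \eta(x)$. We let it evolve so that $H_t(x) - H_s(x)$ is the net number of particles crossing $x$ during $(s,t]$. At an inner bond $x$, a right ring and a left ring replace $H(x)$ respectively by
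\begin{equation} \label{update}
\min\{H(x-1), H(x+1)+1\} \qquad \text{and} \qquad \max\{H(x-1)-1, H(x+1)\}.
\end{equation}
A right ring replaces $H(x)$ by $H(x+1)+1$ at the left boundary bond, and by $H(x-1)$ at the right boundary bond.

\begin{lemm} \label{compare}
Consider open systems on intervals $\Lambda \subset \Lambda'$, with height functions $H$ and $H'$. If $H \geq H'$ on the bonds used by the first system at some time, then this holds at all later times.
\end{lemm}

\begin{proof}
All the update rules are non-decreasing. At a boundary bond of $\Lambda$, the rule for a right ring is at least the minimum in \eqref{update}, while a left ring leaves $H$ unchanged and does not increase $H'$.
\end{proof}

We will condition on some processes while keeping the rings that they do not see. Let $(X_t)$ be a process constructed from the rings of finitely many bonds. For each bond $x$, let $\mathcal{I}_x$ be a set of states in which the rings of $x$ have no effect on $X$. A ring of $x$ at time $t$ is \emph{idle} if $X_{t^-} \in \mathcal{I}_x$. The rings which are not idle determine $X$.

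\begin{lemm} \label{idle}
Conditionally on the rings which are not idle, the idle right and left rings of the bonds $x$ are independent Poisson processes on the sets $\{t : X_{t^-} \in \mathcal{I}_x\}$, with their original rates.
\end{lemm}

\begin{proof}
Let $\Ncal'$ be an independent copy of $\Ncal$. Form a family $\Ncal''$ by using $\Ncal'$ on these sets and $\Ncal$ elsewhere. The choice between $\Ncal$ and $\Ncal'$ is predictable, so $\Ncal''$ has the same deterministic compensators as $\Ncal$, and hence the same law. It produces the same trajectory of $X$ and the same non-idle rings as $\Ncal$, and its idle rings are read from $\Ncal'$.
\end{proof}

\section{The open systems} \label{Open}

\subsection{The stationary current}

Let $N^M(s,t)$ be the net number of particles crossing the slow bond during $(s,t]$ in the open system on $\Lambda_M$ started from $\sigma$ at time $s$. Among the height functions with a given value at the bond $0$, that of $\sigma$ is the largest. By Lemma \ref{compare}, for $L \geq M$ and any configuration at time $s$, the open system on $\Lambda_L$ satisfies
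\begin{equation} \label{bound}
H_t(0) - H_s(0) \leq N^M(s,t).
\end{equation}
The next two propositions are classical (see \cite{JL2,CLST} for $q=0$). We include the short proofs.

\begin{prop} \label{limit}
The limit defining $j(r)$ exists, $0 \leq j(r) \leq r$, and $j_L(r)$ decreases to $j(r)$ as $L \to \infty$.
\end{prop}

\begin{proof}
By \eqref{bound}, $N^L(0,t)$ is non-increasing in $L$ and $N^L(0,s+t) \leq N^L(0,s) + N^L(s,s+t)$. By \eqref{speed}, almost surely $N^L(0,t) = N_t$ for large $L$. The number of rings of the slow bond dominates all these variables in absolute value. Hence $\esp{N^L(0,t)}$ decreases to $\esp{N_t}$, both are subadditive in $t$, and
\[
j(r) = \inf_{t>0} \inf_L \frac{\esp{N^L(0,t)}}{t} = \inf_L j_L(r).
\]
Finally, $N_t$ lies between $0$ and the number of right rings of the slow bond.
\end{proof}

\begin{prop} \label{capacity}
Let $a_M$ be the stationary current of the open system with $M$ sites and no slow bond. Then $\limsup_{M \to \infty} a_M \leq a$.
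\end{prop}

\begin{proof}
The mean current across every bond is $a_M$. Average the stationary measure over the $M$ possible choices of the origin. Any limit point of these averages is translation invariant and stationary for the homogeneous process on $\ZZ$. By Liggett's theorem \cite{Lig76}, such a measure is a mixture of Bernoulli product measures. The current at density $\rho$ is $(1-q)\rho(1-\rho) \leq a$.
\end{proof}

\subsection{A large deviation bound}

Consider the exclusion process on $\{2,\ldots,L\}$, $L \geq 3$, with reservoirs of density $1/2$. This means that the site $2$ is filled at rate $1/2$ and emptied at rate $q/2$, while the site $L$ is emptied at rate $1/2$ and filled at rate $q/2$. The uniform measure $\nu$ is stationary. Start from $\nu$, and let $J_t$ be the net number of particles entering through the site $2$ before time $t$.

\begin{prop} \label{FK}
For every $\epsilon>0$ there exists $c>0$ such that $\prob{J_t \leq (a-\epsilon)t} \leq e^{-ct}$ for all $t$ and $L$.
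\end{prop}

\begin{proof}
We use the usual Feynman--Kac argument. We have $\esp{e^{-sJ_t}} = \langle e^{tG_s} 1 \rangle_\nu$, where $G_s$ is the generator matrix with the off-diagonal entries for filling and emptying the site $2$ multiplied by $e^{-s}$ and $e^{s}$ respectively. Since $\nu$ is uniform and stationary, the rows and the columns of $G_0$ sum to $0$. Each configuration allows exactly one flip at the site $2$. Thus the symmetric part of $G_s$ has non-negative off-diagonal entries, and all its rows sum to
\[
\lambda(s) \eqdef \tfrac14 \left( e^{-s} + qe^{s} - 1 - q \right) = -as + O(s^2).
\]
Its largest eigenvalue is therefore $\lambda(s)$, and the norm of $e^{tG_s}$ in $L^2(\nu)$ is at most $e^{t\lambda(s)}$. Apply Markov's inequality with $s>0$ small.
\end{proof}

\section{The multi-species model} \label{Multi}

In this section we fix $R \geq 1$ and $r \geq 0$ with $j(r) < a$, and we work with the open system on $\Lambda_L$, $L > R$.

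A \emph{marked configuration} is a pair $(\eta,Q)$, where $Q$ is either an empty site of $\eta$ or $\infty$. Let $\eta'$ be $\eta$ with an extra particle at $Q$, and $\eta' \eqdef \eta$ if $Q=\infty$. The basic coupling of $\eta$ and $\eta'$ defines a Markov process $(\eta_t,Q_t)$. Here $Q_t$ is a second class particle, and it is sent to $\infty$ when it leaves through a boundary.

An \emph{intervention} is a map on marked configurations with the following properties: it does not change $\eta$ outside $\Lambda_R$; it does not change $Q$ if $Q \notin \Lambda_R$; and it sends $Q$ into $\Lambda_R \cup \{\infty\}$ if $Q \in \Lambda_R$. We let the process undergo $n$ arbitrary interventions at deterministic times $0 < t_1 < \cdots < t_n$. Our aim is the following estimate.

\begin{theo} \label{escape}
There exist constants $L_0, \theta, c, C > 0$ and $\kappa \geq 1$, depending only on $q$, $r$ and $R$, such that for all $L \geq L_0$, all $\eta_0 \in \Xcal_R$ and $Q_0 \in \Lambda_R$, and any $n$ interventions,
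\[
\esp{e^{-\theta |Q_t|}} \leq C \kappa^n e^{-ct}, \qquad t \geq 0.
\]
\end{theo}

We cut time into blocks $I_k \eqdef (kT,(k+1)T]$, $k \geq 0$, where $T$ will be chosen later. Let $n_k$ be the number of interventions in $I_k$.

\subsection{The flux in the two half-lines}

As in \cite[Proposition 3.2]{Son}, we dominate the right half of the system by a process with a full reservoir. Define $\xi^+$ on $\{1,\ldots,L\}$ as follows. The site $1$ is always occupied. On $\{2,\ldots,L\}$, the process evolves as the open system, using the bonds $1,\ldots,L$. Initially the occupied sites are $1,\ldots,R$, and these sites are filled again at each intervention. Let $A^+(s,t)$ be the number of particles which enter the site $2$ at a ring of the bond $1$ during $(s,t]$.

We call \emph{reflection} the map $x \mapsto 1-x$ combined with the exchange of particles and holes. It preserves the dynamics, and it sends a right ring of $x$ to a right ring of $-x$. Let $\xi^-$ and $A^-$ be the reflected objects. Thus $\xi^-$ lives on $\{-L+1,\ldots,0\}$, uses the bonds $-L,\ldots,-1$, and has the site $0$ always empty. At all times,
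\begin{equation} \label{sandwich}
\eta \leq \eta' \leq \xi^+ \ \text{ on } \{1,\ldots,L\}, \qquad \xi^- \leq \eta \leq \eta' \ \text{ on } \{-L+1,\ldots,0\}.
\end{equation}
Indeed, the inequalities are automatic at the sites $0$ and $1$. A right ring of the bond $1$ makes $\xi^+(2) = 1$, and a left ring of this bond cannot increase $\eta'(2)$. The bond $-1$ is symmetric. The other rings preserve the order, and so do the interventions.

Put $A_k^\pm \eqdef A^\pm(kT,(k+1)T)$. The next lemma says that these fluxes are close to the maximal value $aT$ in most blocks.

\begin{lemm} \label{flux}
For every $\epsilon>0$ there exist $L_0$ and $T_0$ with the following property. For each $T \geq T_0$ there is $c>0$ such that, for all $L \geq L_0$, all $m \geq 1$ and any $n$ intervention times,
\[
\prob{\sum_{k<m} \left( aT - A^\pm_k \right)_+ \geq \epsilon mT + 2R(n+1)} \leq 2e^{-cm}.
\]
\end{lemm}

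\begin{proof}
By reflection we may consider $\xi^+$. Let $H$ be its height function on the bonds $1,\ldots,L$. When the sites $2,\ldots,R$ are filled, we keep $H(x)$ fixed for $x \geq R$. The other heights then increase by at most $R$. We regard the initial state as the result of one filling applied to $H \equiv 0$.

Construct the stationary process of Proposition \ref{FK} from the same rings, accepting each right or left ring of the bonds $1$ and $L$ with probability $1/2$. Give it height $0$ at the bond $1$ at time $0$. Its height function is then initially below $H$, and it stays below $H$ by the argument of Lemma \ref{compare}. Hence
\begin{equation} \label{lower}
A^+(0,mT) \geq J_{mT} - R(n+1).
\end{equation}

By Proposition \ref{capacity}, choose $M$ with $a_M \leq a + \epsilon/8$, and let $L \geq M+1$. Let $\bar A_k$ be the number of particles entering during $I_k$ in the open system on $\{2,\ldots,M+1\}$ started empty at time $kT$. The empty configuration has the largest height function with a given value at the bond $1$. Lemma \ref{compare} therefore gives $A_k^+ \leq \bar A_k + Rn_k$. Together with \eqref{lower} and the identity $(aT-y)_+ = aT - y + (y-aT)_+$, this yields
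\[
\sum_{k<m} \left( aT - A^+_k \right)_+ \leq \left( amT - J_{mT} \right) + \sum_{k<m} \left( \bar A_k - aT \right)_+ + 2R(n+1).
\]
The $\bar A_k$ are i.i.d.\ and dominated by Poisson variables of mean $T$. By the ergodic theorem for finite chains, $\bar A_0/T \to a_M$ in $L^1$ as $T \to \infty$. Thus $\esp{(\bar A_0 - aT)_+} \leq \epsilon T/4$ for large $T$. By Proposition \ref{FK} and Cram\'er's bound, each of the first two terms on the right is less than $\epsilon mT/2$ with probability at least $1-e^{-cm}$.
\end{proof}

\subsection{The depth of the second class particle}

Suppose that $1 \leq Q \leq L$. By \eqref{sandwich}, the right half of the system carries four classes. In decreasing order of priority, they are the particles of $\eta$, the particle $Q$, the remaining particles of $\xi^+$, which we call \emph{third class particles}, and the holes of $\xi^+$. A right ring of an inner bond puts the higher priority on the right, and a left ring puts it on the left. The only exception is that the site $1$ receives a new third class particle whenever it would become a hole.

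The \emph{depth} $d$ is the number of third class particles between the slow bond and $Q$. On the left half we make the reflected definitions, with the roles of $\eta$ and $\eta'$ exchanged. Thus
\[
d \eqdef \sum_{x=1}^{Q-1} \left( \xi^+(x) - \eta(x) \right) \ \text{ if } 1 \leq Q \leq L, \qquad
d \eqdef \sum_{x=Q+1}^{0} \left( \eta'(x) - \xi^-(x) \right) \ \text{ if } Q \leq 0,
\]
and $d \eqdef \infty$ if $Q = \infty$. Clearly $0 \leq d \leq |Q|$. We write $d(t)$ for the depth at time $t$, and $d_k \eqdef d(kT)$.

A \emph{swap} is an exchange of $Q$ with a third class particle. It is \emph{outward} if it increases $d$ and \emph{inward} if it decreases $d$. On both sides, outward swaps are caused by right rings and inward swaps by left rings.

Suppose that $Q$ stays in $\{1,\ldots,L\}$ during $[s,t]$ and that there is no intervention. Apart from swaps, $d$ changes only when a third class particle is created or destroyed at the site $1$. One is created when a particle enters $\xi^+$ at the site $2$, or when a particle of $\eta$ jumps from $1$ to $0$. One is destroyed when a particle of $\eta$ jumps from $0$ to $1$. Hence
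\begin{equation} \label{balance}
d(t) = d(s) + A^+(s,t) - N(s,t) + Z(s,t),
\end{equation}
where $N(s,t)$ is the net number of particles of $\eta$ crossing the slow bond, and $Z(s,t)$ is the number of outward swaps minus the number of inward swaps. On the left half the same identity holds with $A^-$ and $\eta'$. Moreover, at a ring $Q$ can cross the slow bond only if $d=0$.

Let $\Gcal$ be the $\sigma$-field generated by the \emph{whole} trajectories of $\xi^+$ and $\xi^-$, and put $\Hcal_k \eqdef \Gcal \vee \Fcal_{kT}$. The pair $(\xi^+,\xi^-)$ is autonomous, and after time $(k+1)T$ it depends only on its value at that time and on later rings. So, for an $\Fcal_{(k+1)T}$-measurable variable, conditioning on $\Hcal_k$ is the same as conditioning on $\Fcal_{kT}$ and on the trajectory of $(\xi^+,\xi^-)$ during $[kT,(k+1)T]$.

Fix $M \leq L$ and define
\[
A_k \eqdef \min\{A_k^+,A_k^-\}, \qquad \bar N_k \eqdef \max_{kT \leq t \leq (k+1)T} N^M(kT,t), \qquad \beta \eqdef (1+q)r+q.
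\]
Let $\Pi_k$ be the number of rings of the slow bond plus the number of inward swaps during $I_k$.

\begin{lemm} \label{depth}
\begin{itemize}
\item[(i)] For $t \in I_k$ we have $d(t) \geq d_k - \Pi_k - Rn_k$. Conditionally on $\Hcal_k$, the variable $\Pi_k$ is stochastically dominated by a Poisson variable of mean $\beta T$.
\item[(ii)] If $n_k=0$ and $\Pi_k=0$, then $d_{k+1} \geq d_k + A_k$.
\item[(iii)] If $n_k = 0$, there is an integer valued variable $Y_k \geq 0$ with $\prob{Y_k \geq i \mid \Hcal_k} \leq Tq^i$ for all $i \geq 1$, such that
\[
d_k > \bar N_k + Y_k \quad \Longrightarrow \quad d_{k+1} \geq d_k + A_k - \bar N_k - Y_k.
\]
\end{itemize}
\end{lemm}

\begin{proof}
(i) Between interventions, the depth decreases only by one at a time, at a ring of the slow bond or at an inward swap. If $Q \notin \Lambda_R$, an intervention changes at most $R$ terms of the sum defining $d$. If $Q \in \Lambda_R$, then $d \leq R$. This proves the inequality.

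Apply Lemma \ref{idle} after time $kT$ to $X = (\xi^+,\xi^-)$. We declare idle the rings of the slow bond, and those of the inner bonds whose two ends are occupied in $\xi^+$ or empty in $\xi^-$. Every swap is caused by an idle ring, and at each time at most one bond can cause an inward swap. So, given $\Fcal_{kT}$ and the non-idle rings, the events counted by $\Pi_k$ have intensity at most $\beta$.

(ii) The particle $Q$ does not change sides. Either it leaves the system, or \eqref{balance} applies with $N=0$ and $Z \geq 0$.

(iii) By reflection we may assume that $1 \leq Q_{kT} \leq L$. During $I_k$ the triple $X = (\xi^+,\xi^-,\eta)$ is autonomous. Put $\zeta \eqdef \xi^+ - \eta$ on $\{1,\ldots,L\}$. This time we declare idle the rings of the bonds $x \in \{1,\ldots,L-1\}$ with $\zeta(x) = \zeta(x+1) = 1$. Condition on $\Fcal_{kT}$ and on all the other rings of $I_k$. At time $t$, give to each site $x$ with $\zeta_t(x) = 1$ the label
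\[
\sum_{y=1}^{x-1} \zeta_t(y) - d_k - A^+(kT,t) + N(kT,t).
\]
The labels are consecutive integers, and they are determined by the conditioning. By \eqref{balance}, the label of $Q_t$ is $Z(kT,t)$ as long as $Q$ stays in $\{1,\ldots,L\}$.

Define a walk $\tilde Z$ on $\ZZ$ during the whole block, starting from $0$. Whenever the labels $i$ and $i+1$ are on neighboring sites, $\tilde Z$ jumps from $i$ to $i+1$ at the right rings of the bond between them, and from $i+1$ to $i$ at its left rings. Then $\tilde Z_t = Z(kT,t)$ until $Q$ leaves $\{1,\ldots,L\}$. Put $Y_k \eqdef -\min_t \tilde Z_t$.

If $q=0$, then $Y_k=0$. If $q>0$ we argue as in \cite{BS}. By Lemma \ref{idle}, $\tilde Z$ is conditionally a time-inhomogeneous Markov chain. Its rates from $i$ to $i+1$ and from $i+1$ to $i$ are $e_i(t)$ and $qe_i(t)$, with $e_i(t) \in \{0,1\}$. The measure $\pi(i) \eqdef q^{-i}$ is reversible at all times, hence invariant. Since the initial law is at most $\pi$, the conditional probability of $\tilde Z_t = -i+1$ is at most $q^{i-1}$. The mean number of jumps from $-i+1$ to $-i$ during $I_k$ is thus at most $Tq^i$. This proves the tail bound.

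Finally, $N(kT,t) \leq \bar N_k$ by \eqref{bound}. If $d_k > \bar N_k + Y_k$, then \eqref{balance} shows that the depth stays positive during $I_k$, so $Q$ cannot cross the slow bond. Either it leaves the system, or \eqref{balance} holds on the whole block. In both cases the stated inequality follows.
\end{proof}

\subsection{The proof of Theorem \ref{escape}}

Once the depth is large, it increases in a typical block. From a small depth, it becomes large in one block with a positive probability. However, this probability may be much smaller than the frequency of the blocks in which a half-line carries too few particles. We therefore reveal $\Gcal$ first, and we count only those blocks which are not followed by a large accumulated loss.

\subsubsection{The choice of the constants}

Choose $u \in (j(r),a)$, and put $\delta \eqdef (a-u)/4$ and $\epsilon \eqdef \delta/10$. By Proposition \ref{limit}, choose $M$ with $j_M(r) < u$. Take $L_0 \geq M$ and $T_0$ as in Lemma \ref{flux}. As $T \to \infty$, the variable $\bar N_0/T$ converges to $j_M(r)$ almost surely, and also in $L^1$ because $\bar N_0$ is at most the number of rings of the slow bond in $I_0$. We can thus fix $T \geq T_0$ such that
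\[
\esp{(\bar N_0 - uT)_+} < \epsilon T \qquad \text{and} \qquad \sum_{i \geq 1} \min\{1,Tq^i\} < \epsilon T.
\]
Expanding the exponentials at $\theta = 0$, we then fix $\theta \in (0,1]$ such that
\begin{equation} \label{theta}
\esp{e^{2\theta(\bar N_0 - uT)_+}} \leq e^{2\theta\epsilon T}, \qquad \esp{e^{2\theta Y_k} \mid \Hcal_k} \leq e^{2\theta\epsilon T} \ \text{ if } n_k=0.
\end{equation}
None of these choices depends on $L$ or on the interventions. By Lemma \ref{depth}(i) and the inequality $e^\theta - 1 \leq 2\theta$, we also have
\begin{equation} \label{crude}
\esp{e^{\theta \Pi_k} \mid \Hcal_k} \leq e^{2\theta\beta T}.
\end{equation}

\subsubsection{The accumulated loss}

Put
\[
D_k \eqdef (aT - A_k^+)_+ + (aT-A_k^-)_+, \qquad
g_k \eqdef \frac{1}{2\theta} \log \esp{e^{2\theta(\bar N_k - uT)_+} \mid \Hcal_k} \geq 0.
\]
The variable $\bar N_k$ is a function of the rings of $I_k$, which are independent of $\Fcal_{kT}$. Hence $g_k$ is a function of the trajectory of $(\xi^+,\xi^-)$ during $[kT,(k+1)T]$. In particular it is measurable with respect to both $\Gcal$ and $\Fcal_{(k+1)T}$. By \eqref{theta}, $\esp{e^{2\theta g_k} \mid \Fcal_{kT}} \leq e^{2\theta\epsilon T}$. Iterating and using Markov's inequality, we get
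\begin{equation} \label{gsum}
\prob{\sum_{k<m} g_k \geq 2\epsilon mT} \leq e^{-2\theta\epsilon mT}.
\end{equation}

The \emph{loss} of the block $I_k$ is
\[
\ell_k \eqdef \begin{cases}
D_k + g_k + \epsilon T & \text{if } n_k=0,\\
(2\beta T + R + aT)\,n_k & \text{if } n_k \geq 1.
\end{cases}
\]
Fix $m \geq 1$ and define, backward in time,
\[
W_m \eqdef 0, \qquad W_k \eqdef \left( W_{k+1} + \ell_k - \delta T \right)_+ \quad \text{for } 0 \leq k < m.
\]
All these variables are $\Gcal$-measurable. We call $k<m$ \emph{good} if $W_k=0$. A good $k$ satisfies $n_k=0$ and $D_k + W_{k+1} \leq \delta T$.

We have $W_k - W_{k+1} = \ell_k - \delta T$ if $k$ is not good, and $W_k - W_{k+1} \leq 0 \leq \ell_k$ if $k$ is good. Summing over $k$ and using $W_0 \geq 0$ gives
\[
\delta T \cdot \sharp\{k<m : k \text{ is not good}\} \leq \sum_{k<m} \ell_k.
\]
By Lemma \ref{flux} and \eqref{gsum}, with probability at least $1-5e^{-c'm}$ the right hand side is at most $5\epsilon mT + 4R(n+1) + (2\beta T+R+aT)n$. Since $5\epsilon = \delta/2$, we obtain
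\begin{equation} \label{count}
\prob{\sharp\{k<m : k \text{ is good}\} < \frac{m}{2} - C'(n+1)} \leq 5e^{-c'm},
\end{equation}
where $c', C' > 0$ depend only on $q$, $r$ and $R$.

\subsubsection{A supermartingale}

Put $K \eqdef (u+2\delta)T = aT - 2\delta T$ and
\[
\phi_k \eqdef \exp\left( -\theta \left( d_k - K - W_k \right)_+ \right), \qquad 0 \leq k \leq m.
\]
This variable is $\Hcal_k$-measurable. It vanishes from the time when $Q = \infty$, so we may assume $d_k < \infty$ below. We claim that
\begin{equation} \label{onestep}
\esp{\phi_{k+1} \mid \Hcal_k} \leq \exp\left( -\theta \left( d_k - uT - \ell_k - W_{k+1} \right) \right).
\end{equation}
If $n_k \geq 1$, this follows from Lemma \ref{depth}(i), \eqref{crude} and $K \leq aT$. If $n_k=0$, then
\[
\left( d_{k+1} - K - W_{k+1} \right)_+ \geq d_k - \bar N_k - Y_k - D_k - W_{k+1}.
\]
Indeed, when $d_k > \bar N_k + Y_k$ this follows from Lemma \ref{depth}(iii) and $A_k \geq K - D_k$, and otherwise the right hand side is not positive. By the Cauchy--Schwarz inequality and \eqref{theta},
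\[
\esp{e^{\theta(\bar N_k + Y_k)} \mid \Hcal_k} \leq e^{\theta(uT + g_k + \epsilon T)},
\]
which proves \eqref{onestep}.

Since $\ell_k + W_{k+1} \leq W_k + \delta T$, the right hand side of \eqref{onestep} is at most $e^{-\theta\delta T} e^{-\theta(d_k - K - W_k)}$. There are now two cases.
\begin{itemize}
\item If $d_k \geq K + W_k$, then $\esp{\phi_{k+1} \mid \Hcal_k} \leq e^{-\theta\delta T} \phi_k$.
\item If $d_k < K + W_k$, then $\phi_{k+1} \leq 1 = \phi_k$. Suppose in addition that $k$ is good. Given $\Hcal_k$, the event $\Pi_k=0$ has probability at least $e^{-\beta T}$. On this event, Lemma \ref{depth}(ii) gives
\[
d_{k+1} - K - W_{k+1} \geq aT - K - D_k - W_{k+1} \geq \delta T.
\]
Hence $\esp{\phi_{k+1} \mid \Hcal_k} \leq \gamma \eqdef 1 - e^{-\beta T}\left( 1-e^{-\theta\delta T} \right)$.
\end{itemize}
Note that $e^{-\theta\delta T} \leq \gamma < 1$. Thus $\esp{\phi_{k+1} \mid \Hcal_k} \leq \phi_k$ for every $k$, and $\esp{\phi_{k+1} \mid \Hcal_k} \leq \gamma\phi_k$ for every good $k$. The set of good indices is $\Gcal$-measurable, so
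\[
\esp{\phi_m \mid \Gcal} \leq \gamma^{\sharp\{k<m \,:\, k \text{ is good}\}}.
\]
As $e^{-\theta d_m} \leq \phi_m$, we deduce from \eqref{count} that
\[
\esp{e^{-\theta d_m}} \leq 5e^{-c'm} + \gamma^{m/2 - C'(n+1)}.
\]
This bound is trivially true for $m=0$. Finally, for $mT \leq t < (m+1)T$, Lemma \ref{depth}(i) and \eqref{crude} give
\[
\esp{e^{-\theta|Q_t|}} \leq \esp{e^{-\theta d(t)}} \leq e^{2\theta\beta T + \theta Rn}\, \esp{e^{-\theta d_m}}.
\]
Theorem \ref{escape} follows. \qed

\section{The current at all orders} \label{Orders}

We keep $R \geq 1$ and $r \geq 0$ with $j(r)<a$. A map $\psi$ from $\{0,1\}^{\Lambda_R}$ to itself acts on configurations by changing their restriction to $\Lambda_R$. We write $\psi^* f(\eta) \eqdef f(\psi\eta)$. For a family $v = (v_\psi)$ of complex numbers indexed by these maps, put
\[
V \eqdef \sum_\psi v_\psi \left( \psi^* - \mathrm{Id} \right), \qquad |v| \eqdef \sum_\psi |v_\psi|.
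\]
For non-negative rates, these are finite range mechanisms of the kind used at the boundary in \cite{Son}. They need not be attractive or conservative. We prove the following theorem, in which $\Omega_{L,r}+V$ is a finite complex matrix.

\begin{theo} \label{general}
There exist $\epsilon_0, c_0, L_0 > 0$, depending only on $q$, $r$ and $R$, with the following property. For every cylinder function $f$ there are a constant $C_f$ and holomorphic functions $F_L$ and $F$ on $\{|v|<\epsilon_0\}$ such that
\[
\left| e^{t(\Omega_{L,r}+V)} f(\sigma) - F_L(v) \right| \leq C_f e^{-c_0t}, \qquad |F_L(v) - F(v)| \leq C_f e^{-c_0L},
\]
for all $t \geq 0$, all $|v| < \epsilon_0$ and all $L \geq L_0$ such that $\Lambda_L$ contains the support of $f$.
\end{theo}

\subsection{The generations}

Let $S(t) \eqdef e^{t\Omega_{L,r}}$, and let $L_0, \theta, c, C, \kappa$ be given by Theorem \ref{escape}. Let $f$ have its support in $\Lambda_b$, and let $L \geq \max\{L_0,b\}$. For maps $\psi_1,\ldots,\psi_n$ and times $0<t_1<\cdots<t_n<t$, consider
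\begin{equation} \label{G}
G \eqdef S(t_1)\,\psi_1^*\,S(t_2-t_1)\,\psi_2^* \cdots \psi_n^*\,S(t-t_n) f.
\end{equation}
Thus $G(\eta)$ is the mean of $f$ at time $t$ for the process started from $\eta$ and modified by $\psi_i$ at time $t_i$.

\begin{lemm} \label{generations}
For all $\eta, \tilde\eta \in \Xcal_R$,
\[
|G(\eta) - G(\tilde\eta)| \leq 2C \|f\|_\infty e^{\theta b} (2R)^{n+1} \kappa^n e^{-ct}.
\]
\end{lemm}

\begin{proof}
For a function $g$ of the configuration, put $\nabla g(\eta,Q) \eqdef g(\eta') - g(\eta)$. If $\hat S$ is the semigroup of the marked process, the basic coupling gives
\begin{equation} \label{grad1}
|\nabla S(t) g| \leq \hat S(t) |\nabla g|.
\end{equation}

When a map $\psi$ is applied while $Q \in \Lambda_R$, the second class particle is replaced by a new generation of at most $2R$ discrepancies. We follow them one at a time. For $x \in \Lambda_R$, define an intervention $\psi^x$ as follows. If $Q \notin \Lambda_R$, put $\psi^x(\eta,Q) \eqdef (\psi\eta,Q)$. If $Q \in \Lambda_R$, transform $\psi\eta$ into $\psi\eta'$ by updating the sites of $\Lambda_R$ from left to right. If the update at $x$ changes the configuration, let $\psi^x(\eta,Q)$ be the smaller of the two configurations at this step, marked at $x$. If it does not, put $\psi^x(\eta,Q) \eqdef (\eta,\infty)$. By telescoping,
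\begin{equation} \label{grad2}
|\nabla \psi^* g| \leq \sum_{x \in \Lambda_R} |\nabla g| \circ \psi^x.
\end{equation}

In the same way, $|G(\eta) - G(\tilde\eta)|$ is at most a sum of $2R$ terms $|\nabla G(\eta_0,Q_0)|$ with $\eta_0 \in \Xcal_R$ and $Q_0 \in \Lambda_R$. Apply \eqref{grad1} and \eqref{grad2} alternately to \eqref{G}. We obtain at most $(2R)^{n+1}$ terms, one for each line of descent. Each of them is $\esp{|\nabla f(\eta_t,Q_t)|}$ for a marked process with $n$ interventions. Since $|\nabla f| \leq 2\|f\|_\infty e^{\theta(b-|Q|)}$, Theorem \ref{escape} gives the result.
\end{proof}

\subsection{The proof of Theorem \ref{general}}

Put $f_t \eqdef e^{t(\Omega_{L,r}+V)} f$. Iterating Duhamel's formula,
\begin{equation} \label{dyson}
f_t = \sum_{n \geq 0} \int_{0<t_1<\cdots<t_n<t} S(t_1)\,V\,S(t_2-t_1)\,V \cdots V\,S(t-t_n) f \; dt_1 \cdots dt_n.
\end{equation}
The identity is one of the maps $\psi$. So the integrand is a linear combination of functions of the form \eqref{G}, and the moduli of the coefficients sum to at most $(2|v|)^n$. By Lemma \ref{generations}, with $C_1 \eqdef 4RC\|f\|_\infty e^{\theta b}$,
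\[
\max_{\eta,\tilde\eta \in \Xcal_R} |f_t(\eta) - f_t(\tilde\eta)| \leq C_1 e^{-ct} \sum_{n \geq 0} \frac{(4R\kappa|v|t)^n}{n!} \leq C_1 e^{-ct/2},
\]
provided that $|v| < \epsilon_0 \eqdef \min\{1/2,\, c/(8R\kappa)\}$. After integration in $t$, the $n$-th term of this sum is $C_1 c^{-1} (4R\kappa|v|/c)^n$. This is the analogue of the geometric bound on the generations in \cite{Son}.

In the configuration $\sigma$, the only possible transition of the open system is a jump across the slow bond. Therefore
\begin{equation} \label{fromstep}
\frac{d}{dt} f_t(\sigma) = r \bigl[ f_t(\sigma_{0,1}) - f_t(\sigma) \bigr] + \sum_\psi v_\psi \bigl[ f_t(\psi\sigma) - f_t(\sigma) \bigr].
\end{equation}
All the configurations in \eqref{fromstep} belong to $\Xcal_R$, so this derivative has modulus at most $(r+1)C_1e^{-ct/2}$. Hence $f_t(\sigma)$ has a limit $F_L(v)$, and
\begin{equation} \label{time}
|f_t(\sigma) - F_L(v)| \leq C_2 e^{-ct/2},
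\end{equation}
with $C_2$ independent of $L$ and $v$. As a uniform limit of entire functions, $F_L$ is holomorphic.

It remains to compare two volumes $L<L'$. By \eqref{speed}, the values $G(\sigma)$ in these two volumes differ by at most $4\|f\|_\infty e^{2t+R-L}$. By \eqref{dyson}, the two values of $f_t(\sigma)$ differ by at most $e^{2|v|t} \leq e^t$ times this quantity. With \eqref{time}, we get
\[
|F_L(v) - F_{L'}(v)| \leq 2C_2e^{-ct/2} + 4\|f\|_\infty e^{3t+R-L}.
\]
Take $t = L/6$. Then $(F_L)$ converges uniformly and exponentially fast, and its limit $F$ is holomorphic. \qed

\subsection{The proofs of Theorems \ref{main2} and \ref{main1}}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $r \in [0,\bar r]$, so that $j(r)<a$, and take $R=1$. Let $\psi_+$ and $\psi_-$ be the actions of a right ring and of a left ring of the slow bond. For $z \in \CC$, put
\[
v_{\psi_+} \eqdef z-r, \qquad v_{\psi_-} \eqdef q(z-r),
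\]
and let the other rates be $0$. Then $\Omega_{L,r}+V = \Omega_{L,z}$, and Theorem \ref{general} applies in the disc $|z-r| < \epsilon_0/2$. For real $z \geq 0$ in this disc, $\Omega_{L,z}$ is a Markov generator, so $F_L = \langle f \rangle_{\mu_{L,z}}$. By the identity theorem, this rational function of $z$ coincides with $F_L$ in the whole disc. In particular it has no pole there.

Take $f=w$. By \eqref{jL}, $j_L$ has no pole in the disc and converges there uniformly and exponentially fast. By Proposition \ref{limit}, the limit equals $j(z)$ for real $z \geq 0$.

For a general $f$ and real $z \geq 0$ in the disc, let $L \to \infty$ in the first inequality of Theorem \ref{general}. By \eqref{speed}, the process on $\ZZ$ with parameter $z$, started from $\sigma$, satisfies $\left| \esp{f(\eta_t)} - F \right| \leq C_fe^{-c_0t}$. Its law therefore converges weakly to a measure $\mu_z$ with $\langle f \rangle_{\mu_z} = F$. This measure is stationary by the Feller property.

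The discs do not depend on $f$. Let $U$ be the union of finitely many of them which cover $[0,\bar r]$. The holomorphic limits agree on the overlaps, because they are limits of the same rational functions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{known}(i) we have $r_c=1$. Theorem \ref{main2} then shows that $j$ is analytic on $[0,1)$. Suppose that it had an analytic continuation to a neighborhood of $1$. By Theorem \ref{known}(ii), all the derivatives of this continuation would vanish at $1$. It would be constant, equal to $1/4$, which contradicts Theorem \ref{known}(i).

The functions $j_L$ converge uniformly to $j$ on a disc centered at $0$. By Cauchy's formula, their Taylor coefficients converge to those of $j$. By \eqref{stab}, these limits are the $c_k$. Hence \eqref{series} is the Taylor series of $j$ at $0$, and its radius of convergence $\rho$ is positive. By the identity theorem its sum equals $j$ on $[0,\min\{\rho,1\})$, and the previous paragraph gives $\rho \leq 1$. If the series converges at $r=\rho$, then its sum there is $j(\rho)$, by Abel's theorem and the left continuity of $j$ on $(0,1]$.
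\end{proof}

As a check, let $q=0$ and integrate \eqref{fromstep} with $f=w$. This gives
\[
c_2 = \int_0^\infty \bigl[ S(t)w(\sigma_{0,1}) - S(t)w(\sigma) \bigr] dt, \qquad \text{computed at } r=0.
\]
Starting from $\sigma_{0,1}$, the function $w$ becomes $1$ once the site $0$ has been refilled and the site $1$ has been emptied. This takes the maximum of two independent exponential times of mean $1$. Hence $c_2=-3/2$, in agreement with \eqref{series}.

\end{document}
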